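\documentclass[reqno]{amsart}
\usepackage{amssymb}

\renewcommand{\thesubsection}{\thesection\Alph{subsection}}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{rem}[equation]{Remark}
\newtheorem{notn}[equation]{Notation}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\OO}{\mathcal{O}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\EL}{EL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\newcommand{\step}[2]{\medskip\noindent\emph{Step #1. #2}}

\title{Kazhdan groups, cocycles and integrability}
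\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine how much integrability is implied by Kazhdan's property~(T).
Every Kazhdan group has an exponent $s>0$ such that each Borel cocycle over
each of its ergodic probability preserving actions, with values in any group
with a length function, is cohomologous to a cocycle with a finite moment of
order~$s$. Among compactly generated groups, this characterizes property~(T).
It follows that every lattice in a Kazhdan group is $L^s$-integrable and at
most exponentially distorted, and that measure equivalent Kazhdan groups have
a coupling with moments of positive order. No exponent works for all groups:
for each $s>0$ we construct a Kazhdan group with a lattice that is not
$L^s$-integrable.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Many rigidity arguments pass from a lattice to the ambient group, or from a
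group to a measure equivalent one, by means of a cocycle, and they require the
word length of this cocycle to have a finite moment. In known cases the moment
comes from detailed information about the particular lattice. We consider the
problem of whether property~(T) alone provides one. The answer is that it
provides a moment of some positive order, but not of any prescribed order:
\begin{enumerate}
\item If $G$ has property~(T), then there is $s>0$ such that every cocycle over
an ergodic action of~$G$ is cohomologous to an $L^s$-cocycle, whatever the
target group (see~\ref{Main}). For compactly generated groups, the converse
holds (see~\ref{Converse}).
\item Every lattice in a Kazhdan group is $L^s$-integrable for some $s>0$, and
is at most exponentially distorted (see~\ref{Lattice}).
\item Every ergodic measure equivalence or orbit equivalence between countable
Kazhdan groups can be adjusted so that both of its cocycles are~$L^s$ for some
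$s>0$ (see \ref{ME} and~\ref{OE}).
\item For every $s>0$, some Kazhdan group has a lattice that is not
$L^s$-integrable (see~\ref{Example}). In particular, lattices in Kazhdan groups
need not be integrable or square-integrable.
\end{enumerate}
(Acting groups are locally compact and second countable. Actions on probability
spaces are Borel and measure preserving, and the spaces are standard.)

Integrability of lattices was introduced by Shalom \cite{Sh1}, and it is a
hypothesis in \cite{Sh1,Monod,BFGM,MS}; for couplings, see \cite{BFS,DKLT}. It
has been established for higher rank lattices, by means of the
Lubotzky--Mozes--Raghunathan Theorem \cite{LMR,Sh1}, for rank one lattices in a
range of exponents \cite{Sh2}, and for twin building lattices \cite{CR}. The
closest general result that we know is the exponential decay of the measure of
the cusps of a lattice in a Kazhdan group \cite[\S5]{dlS2}. This controls the
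cocycle in the metric of the ambient group, and gives no bound in the word
metric unless the distortion of the lattice is already known. Property~(T) is
also known to constrain cocycles into particular targets, such as amenable
groups \cite[Thm.~9.1.1]{Zimmer} and groups acting on trees \cite{AS}. To our
knowledge, no moment bound was known for general lattices or couplings of
Kazhdan groups, and no non-integrable lattice in a Kazhdan group was known.
For amenable groups there is no bound at all: every unbounded gauge fails for
some pair of measure equivalent groups \cite{DKLT}.

The proof of (1) combines two facts. Property~(T) can be tested on
configurations with a bounded number of points, and a small power of an
arbitrary metric is Euclidean on every such configuration \cite{DM}. The first
fact is a variant of the local forms of property~(T) in \cite{Sh1,Ozawa,dlS1}.
Averaging and then rounding halves the tail of the cocycle, at a bounded cost
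in scale; a similar pair of operations is applied to partitions of finite
graphs by Kun \cite{Kun}.

The exponent that we obtain is less than~$1$, so it does not remove $L^1$ or
$L^2$ hypotheses from superrigidity theorems. It does suffice when the geometry
of the target survives taking small powers of the metric, and we give an
application of this kind to fixed points on $L^p$-spaces (see~\ref{FLp}).

\section{Some lemmas on length functions}

In this section we fix terminology and put property~(T) into a form that
involves only finitely many points at a time. Standard facts about
property~(T) are taken from \cite{BHV}.

\subsection{Length functions and cocycles}

\begin{defn}
Let $H$ be a standard Borel group, and let $G$ act on a probability space
$(X,\mu)$.
\begin{enumerate}
\item A \emph{length function} on~$H$ is a Borel map
$\ell\colon H\to[0,\infty)$ with $\ell(e)=0$, $\ell(h^{-1})=\ell(h)$ and
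$\ell(hh')\le\ell(h)+\ell(h')$.
\item A \emph{cocycle} is a Borel map $\alpha\colon G\times X\to H$ such that,
for all $g,g'\in G$, we have $\alpha(gg',x)=\alpha(g,g'x)\,\alpha(g',x)$ for
a.e.~$x$. The cocycles \emph{cohomologous} to~$\alpha$ are those of the form
$$\alpha^f(g,x)=f(gx)^{-1}\,\alpha(g,x)\,f(x),$$
where $f\colon X\to H$ is Borel.
\item For $s>0$, we say that $\alpha$ is an \emph{$L^s$-cocycle} (with respect
to~$\ell$) if $\int_X\ell\bigl(\alpha(g,x)\bigr)^s\,d\mu(x)<\infty$ for every
$g\in G$.
\end{enumerate}
On a finitely generated group we use a word length, unless another length
function is specified.
\end{defn}

\begin{notn}\label{GNotn}
For a compactly generated group~$G$, we fix
\begin{itemize}
\item a compact, symmetric, generating neighborhood~$O$ of~$e$,
\item the word length $|g|$ defined by~$O$, and
\item the restriction $m$ of left Haar measure to $Q=O^2$, normalized to have
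mass~$1$.
\end{itemize}
We write $m^k$ for the $k$th convolution power of~$m$, and put $C_0=2/m(O)$.
For a Borel function $\psi\ge0$ on~$G$, let $E(\psi)=\int\psi\,dm$.
\end{notn}

\begin{lem}\label{Local}
Let $\psi\colon G\to[0,\infty]$ be Borel, symmetric and subadditive, with
$\psi(e)=0$. Then:
\begin{enumerate}
\item $\psi(g)\le C_0\,E(\psi)\,|g|$ for all $g\ne e$, and
\item if $\psi$ is finite everywhere, then $E(\psi)<\infty$.
\end{enumerate}
\end{lem}

\begin{proof}
For $g\in O$, average the inequality $\psi(g)\le\psi(gh)+\psi(h)$ over
$h\in O$. This gives $\psi(g)\le C_0E(\psi)$, and (1) follows by subadditivity.
If $\psi$ is finite, it is bounded on a set $P$ of positive measure, hence on
the neighborhood $PP^{-1}$ of~$e$, and hence on every compact set.
\end{proof}

The lemma applies to $\psi(g)=\int\ell(\alpha(g,x))^s\,d\mu(x)$ whenever
$\alpha$ is a cocycle and $s\le1$.

\subsection{Small powers of a metric}

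\begin{thm}[Deza--Maehara \cite{DM}]\label{DMThm}
If $(Y,d)$ is a metric space with at most $n$~points, and $0<c\le0.72/n$, then
$(Y,d^c)$ embeds isometrically in a Euclidean space.
\end{thm}

\begin{cor}\label{Unit}
Let
\begin{itemize}
\item $d$ be a pseudometric on a set~$Y$,
\item $n$ be a positive integer, and $t>0$, and
\item $\rho=1-\exp(-t\,d^{1/n})$.
\end{itemize}
Then $\rho$ is a pseudometric, and for any $y_1,\ldots,y_n\in Y$ there are unit
vectors $v_1,\ldots,v_n$ in a Euclidean space with
$\langle v_i,v_j\rangle=1-\rho(y_i,y_j)$.
\end{cor}

\begin{proof}
The function $r\mapsto1-\exp(-tr^{1/n})$ is increasing and concave, and
vanishes at~$0$, so $\rho$ is a pseudometric. Identify points at distance~$0$,
and take $c=1/(2n)$ in Thm.~\ref{DMThm}. This shows that $d(y_i,y_j)^{1/n}$ is a
squared Euclidean distance. The Gaussian kernel is positive definite, so
$\bigl(1-\rho(y_i,y_j)\bigr)$ is a Gram matrix.
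\end{proof}

\subsection{A finite form of property~(T)}

Suppose $G$ has property~(T). Then $G$ is compactly generated and unimodular,
so $m$ is defined and symmetric. There is a constant $\lambda<1$ such that
\begin{equation}\label{Gap}
\|\pi(m)\|\le\lambda
\end{equation}
for every unitary or orthogonal representation~$\pi$ without nonzero invariant
vectors \cite[\S6.2]{BHV}. In particular, if $G$ acts ergodically on $(X,\mu)$,
then every real $u\in L^2(X)$ satisfies
\begin{equation}\label{Poincare}
2(1-\lambda)\Var(u)\le\iint|u(g^{-1}x)-u(x)|^2\,d\mu(x)\,dm(g).
\end{equation}

\begin{defn}
Let $\psi$ be a length function on~$G$. For a compactly supported, real, signed
measure~$\xi$ on~$G$ of total mass~$0$, put
$$q_\psi(\xi)=-\iint\psi(a^{-1}b)\,d\xi(a)\,d\xi(b).$$
We say that $\psi$ is \emph{$n$-negative} if $q_\psi(\xi)\ge0$ whenever the
support of~$\xi$ has at most $n$~points.
\end{defn}

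\begin{prop}\label{FiniteT}
Let $G$ have property~{\rm(T)}, and let $\theta>0$. There are positive integers
$k$, $N$ and~$n$, with $n\ge2N$, such that the following holds. For every
$n$-negative length function $\psi$ on~$G$, there are $a_1,\ldots,a_N\in Q^k$
for which the measure $\nu=\frac1N\sum_i\delta_{a_i}$ satisfies
$$\int q_\psi(g\nu-\nu)\,dm(g)\le\theta\,E(\psi).$$
\end{prop}

\begin{proof}
By Lem.~\ref{Local}, we may assume $E(\psi)=1$, so $\psi(g)\le C_0|g|$. Let
$\mathcal L$ be the space of absolutely continuous, compactly supported
measures of total mass~$0$. For $\xi\in\mathcal L$, the number $q_\psi(\xi)$
is defined for every $\psi\in L^\infty_{\rm loc}(G)$. Put
$$I_k(\psi)=\int q_\psi(gm^k-m^k)\,dm(g).$$
Both $q_\psi(\xi)$ and $I_k(\psi)$ are obtained by integrating $\psi$ against a
compactly supported $L^1$~function.

\step1{There is $k$ such that $I_k(\psi)\le\theta/4$ for every symmetric
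$\psi\in L^\infty_{\rm loc}(G)$ with $0\le\psi(g)\le C_0|g|$ a.e.\ and
$q_\psi\ge0$ on~$\mathcal L$.}
Let $\mathcal H$ be the Hilbert space obtained from $(\mathcal L,q_\psi)$ by
separation and completion. On measures supported in a fixed compact set, the
map $\mathcal L\to\mathcal H$ is continuous for the $L^1$~norm. So left
translation defines a continuous orthogonal representation~$\pi$
on~$\mathcal H$, and $b(g)=gm-m$ is a continuous $1$-cocycle. By property~(T),
$b(g)=\pi(g)v-v$ for some $v$ orthogonal to the invariant vectors.
Integration gives
$$m^k-m=\pi(m)^{k-1}v-v .$$
Since $q_\psi(m^2-m)\le32C_0$, the case $k=2$ and \eqref{Gap} yield
$\|v\|^2\le32C_0/(1-\lambda)^2$. In general,
$$gm^k-m^k=\bigl(\pi(g)-1\bigr)\pi(m)^{k-1}v,$$
so $I_k(\psi)\le4\lambda^{2k-2}\|v\|^2$. This tends to~$0$ uniformly in~$\psi$.

\step2{For this $k$ and all large~$n$, we have $I_k(\psi)\le\theta/2$ for every
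$n$-negative length function with $E(\psi)=1$.}
Otherwise, there are counterexamples $\psi_n$ with $n\to\infty$. After passing
to a subsequence, they converge weak$^*$ on every compact set to a symmetric
function~$\psi$, with $0\le\psi(g)\le C_0|g|$ a.e.\ and $I_k(\psi)\ge\theta/2$.

Let $\nu_1$ and $\nu_2$ be absolutely continuous, compactly supported
probability measures. Let $\hat\nu_1$ and $\hat\nu_2$ be the empirical measures
of independent samples of size $r=\lfloor n/2\rfloor$ from them. Then
$$0\le\mathbb E\,q_{\psi_n}(\hat\nu_1-\hat\nu_2)
=q_{\psi_n}(\nu_1-\nu_2)
+\frac1r\sum_{i=1}^2\iint\psi_n(a^{-1}b)\,d\nu_i(a)\,d\nu_i(b).$$
The last term tends to~$0$, so $q_\psi(\nu_1-\nu_2)\ge0$. Every element
of~$\mathcal L$ is a multiple of such a difference, so this contradicts Step~1.

\step3{Choice of the points.}
Let $\psi$ be as in Step~2, and choose $a_1,\ldots,a_N$ independently with
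law~$m^k$. For $g\in Q$, we have
$$\mathbb E\,q_\psi(g\nu-\nu)
=\Bigl(1-\frac1N\Bigr)q_\psi(gm^k-m^k)+\frac2N\int\psi(a^{-1}ga)\,dm^k(a),$$
and the last term is at most $4C_0(2k+1)/N$. Fix $N$ so that this is at most
$\theta/2$, and integrate over~$g$. It follows that some choice of the~$a_i$
satisfies the required inequality. Finally, increase $n$ so that $n\ge2N$.
\end{proof}

\section{Improving the tail of a cocycle}

The main result of this section is Thm.~\ref{Main}. It is obtained by iterating
Prop.~\ref{Improve}, and it is followed by its non-ergodic form and its
converse.

\begin{notn}\label{CocNotn}
Let
\begin{itemize}
\item $G$ be a group with property~(T), acting ergodically on $(X,\mu)$,
\item $H$ be a standard Borel group with a length function~$\ell$,
\item $\alpha\colon G\times X\to H$ be a cocycle, and
\item $k$, $N$ and $n$ be given by Prop.~\ref{FiniteT} for
$\theta=(1-\lambda)/5000$.
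\end{itemize}
Define left-invariant pseudometrics on~$H$ by
$$d(h,h')=\ell(h^{-1}h')\qquad\text{and}\qquad\rho_t=1-\exp(-t\,d^{1/n}).$$
For Borel $f\colon X\to H$ and $g\in G$, put
$$(gf)(x)=\alpha(g,g^{-1}x)\,f(g^{-1}x).$$
Modulo null sets this is an action of~$G$, and
\begin{equation}\label{Equiv}
d(gf,gf')(gx)=d(f,f')(x),\qquad d(gf,f)(gx)=\ell\bigl(\alpha^f(g,x)\bigr).
\end{equation}
Finally, let
$$\psi_{f,t}(g)=\int_X\rho_t(gf,f)\,d\mu\qquad\text{and}\qquad
E_t(f)=E(\psi_{f,t}).$$
\end{notn}

By \eqref{Equiv}, we have $\psi_{f,t}(a^{-1}b)=\int\rho_t(af,bf)\,d\mu$. So
$\psi_{f,t}$ is a length function on~$G$, and Cor.~\ref{Unit} shows that it is
$n$-negative. Since $\rho_t\le1$, we also have
\begin{equation}\label{Change}
E_t(f')\le E_t(f)+2\,\mu\{f'\ne f\}.
\end{equation}

\begin{prop}\label{Improve}
Assume Notation~\ref{CocNotn}, and put
$$C_1=2kC_0,\qquad\epsilon_0=\frac1{64C_1},\qquad\eta=\frac1{8(1+16C_1)}.$$
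If $E_t(f)\le\epsilon_0$, then there is a Borel map $f'\colon X\to H$ such that
\begin{enumerate}
\item $\mu\{f'\ne f\}\le8C_1E_t(f)$, and
\item $E_{\eta t}(f')\le\frac12E_t(f)$.
\end{enumerate}
\end{prop}

\begin{proof}
Write $\rho=\rho_t$, $\psi=\psi_{f,t}$ and $E=E_t(f)$. Choose $a_1,\ldots,a_N$
and~$\nu$ as in Prop.~\ref{FiniteT}, and define functions on~$X$ by
$$w=\frac1N\sum_i\rho(f,a_if),\qquad V=\frac1{N^2}\sum_{i,j}\rho(a_if,a_jf),
\qquad u=\sqrt{1-V}.$$
Lemma~\ref{Local} gives $\int w\,d\mu\le C_1E$. Since $V\le2w$ and $u\ge1-V$,
\begin{equation}\label{Mean}
\int u\,d\mu\ge1-2C_1E\ge1-\tfrac1{32}.
\end{equation}
For $g\in G$ and $x\in X$, put
$$D(g,x)=\frac2{N^2}\sum_{i,j}\rho(a_if,ga_jf)(x)-V(x)-V(g^{-1}x).$$
Then $\int D(g,x)\,d\mu(x)=q_\psi(g\nu-\nu)$, so
\begin{equation}\label{DSmall}
\iint D\,d\mu\,dm\le\theta E.
\end{equation}

\step1{The set $B=\{V>1/8\}$ has measure at most $512\,\theta E/(1-\lambda)$.}
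Fix $g$ and~$x$. By Cor.~\ref{Unit}, the $2N$ points $(a_if)(x)$ and
$(ga_if)(x)$ are represented by unit vectors. Let $v$ be the mean of the first
$N$ of these, and $v'$ the mean of the others. For a.e.~$x$, we see from
\eqref{Equiv} that
$$\|v\|=u(x),\qquad\|v'\|=u(g^{-1}x),\qquad\|v-v'\|^2=D(g,x).$$
Hence $|u(g^{-1}x)-u(x)|^2\le D(g,x)$; in particular, $D\ge0$ a.e. Now
\eqref{Poincare} and \eqref{DSmall} give
$\Var(u)\le\theta E/\bigl(2(1-\lambda)\bigr)$. On~$B$ we have $u<1-\frac1{16}$,
so, by \eqref{Mean}, $u$ differs from its mean by at least~$\frac1{32}$. Apply
Chebyshev's Inequality.

\step2{Definition of~$f'$.}
If $w(x)\le1/8$, let $f'(x)=f(x)$. Otherwise, let $f'(x)=(a_if)(x)$, where $i$
is the first index that minimizes $\sum_j\rho(a_if,a_jf)(x)$. Conclusion~(1)
follows from Markov's Inequality. In both cases,
\begin{equation}\label{Center}
\frac1N\sum_j\rho(f',a_jf)(x)\le\frac18\qquad\text{for }x\notin B.
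\end{equation}

\step3{Proof of~{\rm(2)}.}
Suppose $x\notin B\cup gB$ and $D(g,x)\le1/8$. Then
$$\frac1{N^2}\sum_{i,j}\rho(a_if,ga_jf)(x)
=\frac{D(g,x)+V(x)+V(g^{-1}x)}2\le\frac3{16}.$$
Apply \eqref{Center} at $x$ and at~$g^{-1}x$, and use \eqref{Equiv} and the
triangle inequality. We obtain, for almost all such~$x$,
$$\rho(gf',f')(x)\le\tfrac18+\tfrac3{16}+\tfrac18<\tfrac12 .$$
Therefore
$$(m\times\mu)\bigl\{(g,x):\rho(gf',f')(x)>\tfrac12\bigr\}
\le2\mu(B)+8\theta E\le E/4 .$$
Wherever $\rho_t\le1/2$, we have $\rho_{\eta t}\le\eta t\,d^{1/n}\le2\eta\rho_t$.
Together with \eqref{Change} and~(1), this gives
$$E_{\eta t}(f')\le E/4+2\eta E_t(f')\le E/4+2\eta(1+16C_1)E=E/2.\qedhere$$
\end{proof}

\begin{thm}\label{Main}
For every group~$G$ with property~{\rm(T)}, there is a number $s=s(G)\in(0,1)$
with the following property. Let
\begin{itemize}
\item $G$ act ergodically on a probability space $(X,\mu)$,
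\item $H$ be a standard Borel group with a length function~$\ell$,
\item $\alpha\colon G\times X\to H$ be a cocycle, and
\item $\epsilon>0$.
\end{itemize}
Then there are a Borel map $f\colon X\to H$ and a constant~$C$ such that
\begin{enumerate}
\item $\int_X\ell\bigl(\alpha^f(g,x)\bigr)^s\,d\mu(x)\le C|g|$ for all
$g\in G$, and
\item $f=e$ outside a set of measure less than~$\epsilon$.
\end{enumerate}
In particular, $\alpha$ is cohomologous to an $L^s$-cocycle.
\end{thm}

\begin{proof}
Choose $s>0$ with $\eta^{-ns}<2$. The numbers $\eta$ and~$n$ depend only
on~$G$, and $s<1$ because $\eta<1/2$.

Let $f_0$ be the constant map~$e$. By dominated convergence, $E_t(f_0)\to0$ as
$t\to0$. Fix $t_0>0$ such that $\delta=E_{t_0}(f_0)$ satisfies
$\delta\le\epsilon_0$ and $16C_1\delta<\epsilon$. Put $t_j=\eta^jt_0$.
Proposition~\ref{Improve} provides maps $f_1,f_2,\ldots$ with
$$E_{t_j}(f_j)\le2^{-j}\delta\qquad\text{and}\qquad
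\mu\{f_{j+1}\ne f_j\}\le8C_1\,2^{-j}\delta .$$
By the Borel--Cantelli Lemma, the sequence $f_j(x)$ is eventually constant for
a.e.~$x$. Let $f(x)$ be its eventual value. Then
$\mu\{f\ne f_j\}\le16C_1\,2^{-j}\delta$, and the case $j=0$ is~(2).

From \eqref{Change}, we have $E_{t_j}(f)\le(1+32C_1)\,2^{-j}\delta$. Also,
$\rho_{t_j}>1/2$ wherever $d>t_j^{-n}$. So \eqref{Equiv} gives
$$(m\times\mu)\bigl\{\ell(\alpha^f)>t_0^{-n}\eta^{-nj}\bigr\}
\le2(1+32C_1)\,2^{-j}\delta\qquad\text{for all }j.$$
Since $\eta^{-ns}<2$, it follows that $\iint\ell(\alpha^f)^s\,d\mu\,dm<\infty$.
Now (1) is a consequence of Lem.~\ref{Local}.
\end{proof}

\begin{cor}\label{NonErg}
Let
\begin{itemize}
\item $G$ have property~{\rm(T)}, and act on $(X,\mu)$, with ergodic
decomposition $\mu=\int_\Omega\mu_\omega\,d\omega$,
\item $H$ be a locally compact, second countable group with a length
function~$\ell$, and
\item $\alpha\colon G\times X\to H$ be a cocycle.
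\end{itemize}
Then $\alpha$ is cohomologous to a cocycle that is an $L^{s(G)}$-cocycle over
$(X,\mu_\omega)$ for a.e.~$\omega$.
\end{cor}

\begin{proof}
We use the selection theorem of Fisher, Morris and Whyte
\cite[Thm.~3.4]{FMW}. As explained in \cite[\S2]{FMW}, we may assume that
$\alpha$ is strict and that $X=\Omega\times S$, where each $\mu_\omega$ is
equivalent to a fixed measure on~$S$. Let $\mathbf F$ be the Polish space of
measurable maps $G\times S\to H$, modulo null sets, and let
$\mathcal F\subset\Omega\times\mathbf F$ be analytic. The theorem states that
if almost every restriction $\alpha_\omega$ is cohomologous to a cocycle in the
fiber~$\mathcal F_\omega$, then $\alpha$ is cohomologous to a cocycle~$\beta$
with $\beta_\omega\in\mathcal F_\omega$ for a.e.~$\omega$. Take for $\mathcal F$
the Borel set
$$\Bigl\{(\omega,\phi):\iint\ell(\phi)^{s(G)}\,d\mu_\omega\,dm<\infty\Bigr\}.$$
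The hypothesis holds by Thm.~\ref{Main}, and Lem.~\ref{Local} completes the
proof.
\end{proof}

\begin{prop}\label{Converse}
Suppose $G$ is compactly generated and does not have property~{\rm(T)}. Then
there are an ergodic action of~$G$ and a cocycle $\alpha\colon G\times X\to\ZZ$
that is not cohomologous to an $L^s$-cocycle for any $s>0$.
\end{prop}

\begin{proof}
For an action of~$G$ and a measurable function $u\colon X\to[0,1]$, put
$$\partial(u)=\iint|u(gx)-u(x)|\,d\mu(x)\,dm(g).$$
By the Connes--Weiss Theorem \cite{CW}, \cite[\S6.3]{BHV}, there are an ergodic
action, a number $c>0$, and sets $A_j$ with $c\le\mu(A_j)\le1-c$ and
$\partial(1_{A_j})\to0$. Let
$$\delta_j=\inf\bigl\{\partial(u):0\le u\le1,\ \|u-1_{A_j}\|_1\le c/2\bigr\}.$$
The infimum is attained, because $\partial$ is convex and continuous, and the
set of competitors is weakly compact in $L^2(X)$. No competitor is constant,
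so $\delta_j>0$ by ergodicity. Pass to a subsequence such that
$\sum_{i>j}\partial(1_{A_i})\le\delta_j/2$ for all~$j$. Choose positive
integers~$R_j$ with
$$R_j^{-1/j}\le\delta_j/j\qquad\text{and}\qquad R_j\ge j+j\sum_{i<j}R_i,$$
and define
$$\alpha(g,x)=\sum_jR_j\bigl(1_{A_j}(gx)-1_{A_j}(x)\bigr).$$
Lemma~\ref{Local} shows that $\sum_j\mu(gA_j\mathbin\triangle A_j)<\infty$ for
each~$g$. So the sum is a.e.\ finite, and $\alpha$ is a cocycle.

Suppose $\beta(g,x)=\alpha(g,x)+h(gx)-h(x)$ is an $L^s$-cocycle, with $s\le1$.
Then $M=\iint|\beta|^s\,d\mu\,dm$ is finite, by Lem.~\ref{Local}. Let $u_j$ be
the truncation to $[0,1]$ of $R_j^{-1}\bigl(h+\sum_{i\le j}R_i1_{A_i}\bigr)$.
Then $\|u_j-1_{A_j}\|_1\to0$. Furthermore,
$$|u_j(gx)-u_j(x)|\le\min\bigl(1,|\beta(g,x)|/R_j\bigr)
\le R_j^{-s}|\beta(g,x)|^s,$$
unless some $A_i$ with $i>j$ separates $x$ from~$gx$. Thus, for all large~$j$,
$$\delta_j\le\partial(u_j)\le\delta_j/2+MR_j^{-s}\le\delta_j/2+M\delta_j/j,$$
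which is impossible.
\end{proof}

\section{Integrability of lattices and couplings}

We now apply Thm.~\ref{Main} to the cocycles that arise from lattices, measure
equivalences and orbit equivalences. Every lattice in a Kazhdan group has
property~(T), and so is finitely generated.

\begin{defn}[cf.\ \cite{Sh1}]
Let $\Lambda$ be a finitely generated lattice in~$G$, with word
length~$|\cdot|_\Lambda$, and let $X=G/\Lambda$. Each Borel section
$\sigma\colon X\to G$ defines a cocycle
$$\alpha_\sigma(g,x)=\sigma(gx)^{-1}g\,\sigma(x)\in\Lambda .$$
We say that $\Lambda$ is \emph{$L^s$-integrable} if $\alpha_\sigma$ is an
$L^s$-cocycle for some~$\sigma$.
\end{defn}

The other sections are the maps $\sigma f$ with $f\colon X\to\Lambda$, and
$\alpha_{\sigma f}=\alpha_\sigma^f$.

\begin{cor}\label{Lattice}
Let $G$ have property~{\rm(T)}. There is a constant~$c$ such that, for every
lattice $\Lambda$ in~$G$,
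\begin{enumerate}
\item $\Lambda$ is $L^{s(G)}$-integrable, and
\item there is $C_\Lambda$ with $|\gamma|_\Lambda\le C_\Lambda e^{c|\gamma|}$
for all $\gamma\in\Lambda$.
\end{enumerate}
\end{cor}

\begin{proof}
Conclusion (1) is a special case of Thm.~\ref{Main}. Let $s=s(G)$, and let
$\sigma$ be a section with $\int|\alpha_\sigma(g,x)|_\Lambda^s\,d\mu\le C|g|$.
Normalize Haar measure so that $\vol(\sigma(X))=1$. Choose $r$ so that
$P=\sigma(X)\cap O^r$ has positive measure. If $y\in P$ and
$g\in P\gamma y^{-1}$, then $\alpha_\sigma(g,y\Lambda)=\gamma$ and
$|g|\le|\gamma|+2r$. Since $G$ is unimodular, integration over such pairs gives
$$\vol(P)^2\,|\gamma|_\Lambda^s\le C\,(|\gamma|+2r)\vol\bigl(O^{|\gamma|+2r}\bigr).$$
If $O^2$ is covered by $\kappa$ left translates of~$O$, then
$\vol(O^j)\le\kappa^j\vol(O)$. So (2) holds with $c=(1+\log\kappa)/s$.
\end{proof}

\begin{rem}
Exponential distortion does occur: it is exhibited by the cusp subgroups of the
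non-uniform lattices in $\Sp(n,1)$, $n\ge2$.
\end{rem}

Recall that a \emph{coupling} of countable groups $\Gamma$ and~$\Lambda$ is a
standard measure space~$\Omega$ with commuting, measure preserving actions of
the two groups, each of which has a fundamental domain of finite measure. A
fundamental domain for~$\Lambda$ defines a cocycle
$\Gamma\times\Omega/\Lambda\to\Lambda$, and symmetrically. Measure equivalent
groups have a coupling on which $\Gamma\times\Lambda$ is ergodic, and if one of
them has property~(T), then so does the other \cite{Furman}.

\begin{cor}\label{ME}
Every ergodic coupling of countable Kazhdan groups $\Gamma$ and~$\Lambda$ has
fundamental domains for which
\begin{enumerate}
\item the cocycle $\Gamma\times\Omega/\Lambda\to\Lambda$ is an
$L^{s(\Gamma)}$-cocycle, and
\item the cocycle $\Lambda\times\Omega/\Gamma\to\Gamma$ is an
$L^{s(\Lambda)}$-cocycle.
\end{enumerate}
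\end{cor}

\begin{proof}
The group $\Gamma$ is ergodic on $\Omega/\Lambda$, and varying the fundamental
domain for~$\Lambda$ varies the first cocycle over its entire cohomology class.
So (1) follows from Thm.~\ref{Main}. The fundamental domain for~$\Gamma$ can be
chosen independently, and gives~(2).
\end{proof}

For an orbit equivalence, the two cocycles must be changed by a single
bijection. We find one by a greedy matching argument, of the kind familiar from
\cite{LN}.

\begin{cor}\label{OE}
Let
\begin{itemize}
\item $\Gamma$ and $\Lambda$ be countably infinite Kazhdan groups, with free
ergodic actions on $(X,\mu)$ that have the same orbits, and
\item $d_\Gamma$ and $d_\Lambda$ be the resulting word metrics on each orbit.
\end{itemize}
Then there are $s>0$ and a measure preserving bijection $T$ of~$X$, which maps
almost every orbit to itself, such that the functions
$$x\mapsto d_\Lambda(T\gamma x,Tx)\qquad\text{and}\qquad
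x\mapsto d_\Gamma(T^{-1}\gamma'x,T^{-1}x)$$
belong to $L^s(X)$, for all $\gamma\in\Gamma$ and $\gamma'\in\Lambda$.
\end{cor}

\begin{proof}
Apply Thm.~\ref{Main} to the cocycle defined by $\gamma x=\alpha(\gamma,x)x$,
and put $F_1(x)=f(x)^{-1}x$. Then
\begin{equation}\label{F1}
\int d_\Lambda(F_1\gamma x,F_1x)^{s(\Gamma)}\,d\mu(x)\le C|\gamma| .
\end{equation}
Let $F_2$ be the analogous map with the roles of the groups reversed. By
Thm.~\ref{Main}(2), we may assume that $F_1$ and $F_2$ are both the identity on
a set~$A$ with $\mu(A)>1/2$. Choose $A'\subset A$ with
$\mu(A')=\mu(X\smallsetminus A)$.

List the elements of~$\Gamma$ in order of length. Use each in turn to match as
many as possible of the unmatched points of $X\smallsetminus A$ with unmatched
points of~$A'$. After all elements of~$Q^r$ have been used, the unmatched sets
$U$ and~$U'$ have equal measure and satisfy
$\langle\pi(m)^r1_U,1_{U'}\rangle=0$, where $\pi$ is the representation on
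$L^2(X)$. So $\mu(U)\le\lambda^r$, by \eqref{Gap}. We obtain a measure
preserving bijection $T_1\colon X\smallsetminus A\to A'$ (modulo null sets)
such that $d_\Gamma(x,T_1x)$ has an exponentially decaying tail. Construct
$T_2$ in the same way from~$\Lambda$. Let $T$ be the identity on~$A$, and
$T_2^{-1}T_1$ on $X\smallsetminus A$.

We have $T=F_1$ on~$A$. For $x\notin A$, the point $T_1x$ is fixed by~$F_1$, so
$$d_\Lambda(Tx,F_1x)\le d_\Lambda(Tx,T_2Tx)+d_\Lambda(F_1T_1x,F_1x).$$
The first term has an exponentially decaying tail. By \eqref{F1}, the second
exceeds~$R$ on a set of measure at most
$$\lambda^r+2Cr\,(\#Q)^rR^{-s(\Gamma)},$$
for every~$r$. Taking $r$ to be a small multiple of $\log R$, we see that
$d_\Lambda(Tx,F_1x)$ has a finite moment of some positive order. Combined with
\eqref{F1}, this proves the first assertion. The second is symmetric.
\end{proof}

The fixed point property on $L^p$-spaces is known to pass to $L^p$-integrable
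lattices \cite{BFGM,MS}. With a stronger hypothesis on the ambient group, no
hypothesis on the lattice is needed.

\begin{cor}\label{FLp}
Suppose every continuous affine isometric action of~$G$ on a space of the form
$L^2(X;L^q)$, with $2\le q<\infty$, has a fixed point. {\rm(}These spaces are
uniformly convex.{\rm)} Then, for every lattice $\Lambda$ in~$G$ and every
$p\in(1,\infty)$, each affine isometric action of~$\Lambda$ on an $L^p$-space
has a fixed point.
\end{cor}

\begin{proof}
The case $q=2$ shows that $G$ has property~(T). Consider an action of~$\Lambda$
on an $L^p$-space, which we may assume to be separable, and let
$b(\gamma)=\gamma\cdot0$. Marrakchi and de~la~Salle \cite[Thm.~1]{MS} proved
that, for each $q\ge p$, there is an affine isometric action on an
$L^q$-space~$W$ whose translation part~$b'$ satisfies
$\|b'(\gamma)\|_q^q=\|b(\gamma)\|_p^p$. Take $q=2p/s(G)$. Then
$\|b'(\gamma)\|_q^2\le C|\gamma|_\Lambda^{s(G)}$.

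Let $\sigma$ be a section as in Cor.~\ref{Lattice}(1). The formula
$(g\xi)(gx)=\alpha_\sigma(g,x)\cdot\xi(x)$ defines an affine isometric action
of~$G$ on $L^2(G/\Lambda;W)$. It is measurable, and therefore continuous. Let
$\xi$ be a fixed point. The map
$$G\to W,\qquad g\mapsto\bigl(g^{-1}\sigma(g\Lambda)\bigr)\cdot\xi(g\Lambda)$$
is invariant under left translations, so it is a.e.\ constant. It is also
$\Lambda$-equivariant, so its value is fixed by~$\Lambda$. Thus $b'$ is bounded.
Hence $b$ is bounded, and the circumcenter of an orbit is a fixed point.
\end{proof}

\section{Non-integrable lattices in Kazhdan groups}

The purpose of this section is to show that the exponent in Thm.~\ref{Main} and
Cor.~\ref{Lattice} cannot be made independent of~$G$. The examples are
extensions of $\SL_3$ over a local field by a discrete group of functions on
the projective plane. These functions are twisted by an automorphism of rapid
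growth.

\begin{notn}\label{ExNotn}
Let
\begin{itemize}
\item $\KK=\FF_2(\!(\varpi)\!)$ and $\OO=\FF_2[\![\varpi]\!]$, with
valuation~$v$,
\item $v(y)=\min_iv(y_i)$, for $y\in\KK^3\smallsetminus\{0\}$,
\item $G_0=\SL_3(\KK)$, $K=\SL_3(\OO)$, and
$\Lambda_0=\SL_3(\FF_2[\varpi^{-1}])$, which is a lattice in~$G_0$,
\item $Z=\mathbb P^2(\KK)$ and $D=\{[1:a:b]:a,b\in\OO\}\subset Z$,
\item $R=\FF_2[\ZZ^2]$ be the ring of Laurent polynomials in two variables,
\item $H=\EL_3(R)$ be the group generated by the elementary matrices
$e_{ij}(r)$, which has property~(T) \cite{EJ}, and
\item $\Phi$ be the automorphism of $R$, and of~$H$, induced by a matrix
$A\in\SL_2(\ZZ)$ with an eigenvalue $\tau>1$.
\end{itemize}
Let $L$ be the countable group of locally constant maps
$f\colon\KK^3\smallsetminus\{0\}\to H$ such that
$$f(cy)=\Phi^{v(c)}\bigl(f(y)\bigr)\qquad\text{for all }c\in\KK^\times .$$
The group $G_0$ acts on~$L$ by $(gf)(y)=f(g^{-1}y)$, with open stabilizers.
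Give $L$ the discrete topology, and put
$$G=L\rtimes G_0\qquad\text{and}\qquad\Lambda=L\rtimes\Lambda_0 .$$
Then $G$ is a totally disconnected, locally compact, second countable group,
and $\Lambda$ is a lattice in~$G$.

For $h\in H$ and a clopen set $U\subset Z$, define $h_U\in L$ by
$$h_U(y)=\begin{cases}\Phi^{v(y)}(h)&\text{if }[y]\in U,\\ e&\text{otherwise.}\end{cases}$$
\end{notn}

The map $h\mapsto h_U$ is a homomorphism. Every element of~$L$ is a product
$\prod_i(h_i)_{U_i}$ over some finite clopen partition of~$Z$. If $\Phi(h)=h$,
then $gh_Ug^{-1}=h_{gU}$ for all $g\in G_0$.

\begin{thm}\label{Example}
Assume Notation~\ref{ExNotn}. Then:
\begin{enumerate}
\item $G$ has property~{\rm(T)}, and
\item if $s>0$ and $\tau^{2s}>2^{27}$, then $\Lambda$ is not $L^s$-integrable.
\end{enumerate}
Since $\tau$ can be arbitrarily large, there is, for every $s>0$, a lattice in
a Kazhdan group that is not $L^s$-integrable.
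\end{thm}

\begin{proof}
(1) Let $\pi$ be a unitary representation of~$G$, let $\xi$ be a
$G_0$-invariant unit vector, and put $\psi(f)=\|\pi(f)\xi-\xi\|$. We will find a
finite set $F\subset L$ and a constant~$C$, independent of $\pi$ and~$\xi$, such
that
\begin{equation}\label{LBound}
\sup_{f\in L}\psi(f)\le C\max_{f\in F}\psi(f).
\end{equation}
This suffices. Indeed, $G_0$ has property~(T), so if $\pi$ almost has invariant
vectors, then $\xi$ can be chosen so that the right-hand side is less
than~$1$. The vector of least norm in the closed convex hull of $\pi(G)\xi$ is
then nonzero and invariant.

Let $a=e_{12}(1)$, $b=e_{23}(1)$ and $z=e_{13}(1)$. By Lem.~\ref{Heis} below,
\begin{equation}\label{zBound}
\psi(z_U)\le2\bigl(\psi(a_D)+\psi(b_D)\bigr)\qquad\text{for every clopen }U.
\end{equation}
The elements $e_{ij}(1)$ are all conjugate to~$z$, and
$e_{ik}(r)=[e_{ij}(r),e_{jk}(1)]$ for distinct $i,j,k$. So $z$ generates $H$ as
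a normal subgroup. Fix a finite symmetric generating set $S$ of~$H$ that
contains~$e$, and write each $h\in S$ as a product of conjugates $pzp^{-1}$,
with $p\in H$. Then $h_U$ is the corresponding product of the elements
$p_Z^{\vphantom{1}}z_Up_Z^{-1}$. Let $F$ consist of $a_D$, $b_D$, and the
finitely many elements $p_Z$ that occur. From \eqref{zBound}, we obtain a
constant~$C'$ such that
\begin{equation}\label{SBound}
\psi(h_U)\le C'\max_F\psi\qquad\text{for all $h\in S$ and all clopen $U$.}
\end{equation}

Since $H$ has property~(T), there is $\lambda'<1$ such that, in every unitary
representation of~$H$, the average over~$S$ has spectrum in
$[-\lambda',\lambda']\cup\{1\}$, and its fixed vectors are the invariant
vectors. Given a clopen partition $U_1,\ldots,U_M$ of~$Z$, let
$J\cong H^M$ be the group of all products $\prod_i(h_i)_{U_i}$, and let $T$ be
the average of~$\pi$ over $S^M\subset J$. The operator $T$ is a product of $M$
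commuting averages of the above kind. So it has norm at most~$\lambda'$ on the
orthogonal complement of the $J$-invariant vectors, whatever the value of~$M$.
Every element of~$S^M$ has the form $\prod_{h\in S}h_{U(h)}$, with disjoint
clopen sets $U(h)$. Therefore, by \eqref{SBound},
$$\sup_{f\in J}\psi(f)\le\frac{2\,\|\xi-T\xi\|}{1-\lambda'}
\le\frac{2\,(\#S)\,C'}{1-\lambda'}\max_F\psi .$$
The groups $J$ exhaust~$L$, so this proves \eqref{LBound}.

\smallskip
(2) Choose a nonzero linear form $\omega\colon\ZZ^2\to\RR$ with
$\omega\circ A=\tau\omega$. For $r\in R$, let $\deg r$ be the maximum of
$|\omega|$ over the exponents of the monomials in~$r$ (with $\deg0=0$). For
$h\in H$, let $\deg h$ be the largest degree of an entry. Then
$$\deg(hh')\le\deg h+\deg h',\qquad\deg\Phi(h)=\tau\deg h,\qquad
\deg\tr h\le\deg h .$$
The set $Y=\FF_2[\varpi^{-1}]^3\smallsetminus\{0\}$ is $\Lambda_0$-invariant,
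and $v\le0$ on~$Y$. Hence
$$\ell(f\gamma)=\sup_{y\in Y}\deg f(y)\qquad(f\in L,\ \gamma\in\Lambda_0)$$
defines a finite, subadditive function on~$\Lambda$. So
$\ell\le C|\cdot|_\Lambda$ for some~$C$.

Choose a monomial $u\in R$ with $\deg u>0$, and let $h=e_{12}(u)e_{21}(1)$, so
that $\tr h=1+u$. Let $\sigma$ be any Borel section of
$X=G/\Lambda=G_0/\Lambda_0$. For $x\in X$, write $\sigma(x)=gf$, with $g\in G_0$
and $f\in L$. The group $L$ acts trivially on~$X$, so
$$\alpha_\sigma(h_Z,x)=f^{-1}(g^{-1}h_Zg)f .$$
The value of this element at $y\in Y$ is conjugate in~$H$ to
$\Phi^{v(gy)}(h)$. Taking traces, we find
\begin{equation}\label{Trace}
C\,|\alpha_\sigma(h_Z,x)|_\Lambda\ge(\deg u)\,\sup_{y\in Y}\tau^{v(gy)} .
\end{equation}
The right-hand side depends only on $x=g\Lambda_0$, and not on~$\sigma$.

Let $d_j=\diag(\varpi^{-2j},\varpi^j,\varpi^j)$, and let $X_j$ be the $K$-orbit
of $d_j^{-1}\Lambda_0$ in~$X$. On~$X_j$, the supremum in \eqref{Trace} is at
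least~$\tau^{2j}$, as we see by taking $g\in Kd_j^{-1}$ and $y=(1,0,0)$. The
entries of any matrix in $\Lambda_0\cap d_jKd_j^{-1}$ are polynomials
in~$\varpi^{-1}$ of degree at most~$3j$. So this group has order at most
$2^{9(3j+1)}$, and therefore $\mu(X_j)\ge c\,2^{-27j}$ for some $c>0$. It follows
that there is $c'>0$ with
$$\int_X|\alpha_\sigma(h_Z,x)|_\Lambda^s\,d\mu(x)
\ge c'\,\bigl(\tau^{2s}2^{-27}\bigr)^j\qquad\text{for every }j.$$
Thus the integral is infinite.
\end{proof}

\begin{rem}
The proof of (2) uses only the element $h_Z$, which lies in~$\Lambda$, and
$\Lambda$ is ergodic on $G/\Lambda$ by the Howe--Moore Theorem \cite{HM}. So
$s(\Lambda)$ is also forced to be small. Hence no exponent is valid for all
countable Kazhdan groups either.
\end{rem}

It remains to prove the estimate \eqref{zBound}. Its source is the fact that
$D$ is the intersection of two of its translates that are arbitrarily far away.

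\begin{lem}\label{Heis}
Let
\begin{itemize}
\item $G$ be as in Notation~\ref{ExNotn},
\item $a=e_{12}(1)$, $b=e_{23}(1)$ and $z=e_{13}(1)$,
\item $\pi$ be a unitary representation of~$G$, and
\item $\xi$ be a $G_0$-invariant unit vector.
\end{itemize}
Then, for every clopen set $U\subset Z$,
$$\|\pi(z_U)\xi-\xi\|^2\le4\,\|\pi(a_D)\xi-\xi\|^2+4\,\|\pi(b_D)\xi-\xi\|^2 .$$
\end{lem}

\begin{proof}
The elements $a$, $b$ and $z=[a,b]$ are involutions fixed by~$\Phi$, and $z$
commutes with $a$ and~$b$. Let $P$ be the projection onto the $G_0$-invariant
vectors, and put
$$p=\tfrac12\bigl(1-\pi(z_D)\bigr)\qquad\text{and}\qquad
\Delta=2-\pi(a_D)-\pi(b_D)\ge0 .$$

\step1{Every $G_0$-invariant vector $\zeta$ satisfies
$(2-\sqrt2)\,\|p\zeta\|^2\le\langle\Delta\zeta,Pp\zeta\rangle$.}
Let
$$g_j=\diag(\varpi^j,\varpi^j,\varpi^{-2j})\qquad\text{and}\qquad
g_j'=\diag(\varpi^j,\varpi^{-2j},\varpi^j).$$
For $j\ge0$, we have $g_jD\cap g_j'D=D$, so $[a_{g_jD},b_{g_j'D}]=z_D$. Thus the
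self-adjoint involutions $u_j=\pi(a_{g_jD})$ and $u_j'=\pi(b_{g_j'D})$ commute
with~$p$, and anticommute on its range. On that range, $(u_j+u_j')^2=2$.
Therefore
\begin{align*}
(2-\sqrt2)\,\|p\zeta\|^2&\le\bigl\langle(2-u_j-u_j')\zeta,\ p\zeta\bigr\rangle\\
&=\bigl\langle\pi(g_j)\bigl(1-\pi(a_D)\bigr)\zeta
+\pi(g_j')\bigl(1-\pi(b_D)\bigr)\zeta,\ p\zeta\bigr\rangle .
\end{align*}
By the Howe--Moore Theorem \cite{HM}, both $\pi(g_j)$ and $\pi(g_j')$ converge
weakly to~$P$. Let $j\to\infty$.

\step2{Localization over the invariant sets of the spectral measure.}
The elements $z_U$ form a countable abelian group~$\Sigma$. It is normalized
by~$G_0$, and it commutes with $a_D$ and~$b_D$. The spectral measure $\nu$
of~$\xi$ on the dual group~$\widehat\Sigma$ is $G_0$-invariant. We regard
bounded Borel functions on~$\widehat\Sigma$ as operators, by the spectral
theorem. These operators commute with~$\Delta$, and $\phi\mapsto\phi\xi$ extends
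to a $G_0$-equivariant isometric embedding of $L^2(\nu)$. The projection $p$ is
the indicator function of $\{\chi:\chi(z_D)=-1\}$. Let $\bar p$ be its
conditional expectation on the $G_0$-invariant sets.

For $\delta>0$, let $r$ be the indicator function of $\{\bar p>\delta\}$. The
vector $\zeta=r\bar p^{-1/2}\xi$ is $G_0$-invariant, and satisfies
$$\|p\zeta\|^2=\nu\{\bar p>\delta\}\qquad\text{and}\qquad Pp\zeta=\bar p\zeta .$$
So Step~1 gives
$$(2-\sqrt2)\,\nu\{\bar p>\delta\}\le\langle\Delta r\xi,r\xi\rangle
\le\langle\Delta\xi,\xi\rangle .$$

On the invariant set $\{\bar p=0\}$, almost every character is trivial
on~$z_D$, and hence on each of the countably many elements $z_{gD}$. These
elements generate~$\Sigma$. Indeed, with $d_j$ as in the proof of
Thm.~\ref{Example} and $j\ge1$, the $K$-translates of $d_jD$ are the fibers of
the reduction map $Z\to\mathbb P^2(\OO/\varpi^{3j}\OO)$, so every clopen set is
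a finite disjoint union of translates of~$D$. Letting $\delta\to0$, we conclude
that
$$\nu\{\chi\ne1\}\le\langle\Delta\xi,\xi\rangle/(2-\sqrt2).$$
The lemma follows, because $\|\pi(z_U)\xi-\xi\|^2\le4\,\nu\{\chi\ne1\}$ and
$$2\langle\Delta\xi,\xi\rangle=\|\pi(a_D)\xi-\xi\|^2+\|\pi(b_D)\xi-\xi\|^2 .\qedhere$$
\end{proof}

\end{document}
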